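\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\wX}{\widetilde X}
\newcommand{\db}{\bar\partial}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\title[Bloch and Fermi varieties on homology covers]{Irreducibility of Bloch and Fermi varieties on homology covers of closed surfaces}
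\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a closed oriented Riemannian surface of genus at least two. For every magnetic Schr\"odinger operator on $X$, lifted to the homology cover, we show that the Bloch variety and the Fermi variety at each complex energy are irreducible modulo periodicity. In the self-adjoint case it follows that local perturbations create no eigenvalues inside spectral bands, and that the twisted spectrum is simple for almost every unitary character. The proof follows an arbitrary component to infinity in the direction of a theta characteristic. There, after lattice translations, the Fermi variety approaches two theta divisors and joins them.
\end{abstract}
\maketitle

\section{Introduction and main results}

We consider periodic Schr\"odinger operators whose period cell is a surface of higher genus. Throughout, $X$ is a closed connected oriented surface of genus $g\ge2$ with a smooth Riemannian metric, $A$ is a smooth real $1$-form on $X$, and $V\in L^\infty(X;\C)$. The \emph{homology cover} $\wX$ is the maximal abelian cover of $X$; its deck group is $H_1(X,\Z)\cong\Z^{2g}$. On $\wX$ we have the periodic operator
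\[
 H=(d+iA)^*(d+iA)+V.
\]
Up to sign and conjugation by a positive function, every formally self-adjoint scalar elliptic operator of second order on $X$ with smooth coefficients has this form.

Quasimomenta are harmonic $1$-forms. Let $\cH\cong\C^{2g}$ be the space of complex harmonic $1$-forms on $X$, let $\cH_\R$ be the real ones, and let $\Lambda\subset\cH_\R$ be the lattice of forms with periods in $2\pi\Z$. Fix $x_0\in\wX$ and put $\langle k,x\rangle=\int_{x_0}^xk$. For $k\in\cH$ the operator
\[
 H(k)=e^{-i\langle k,\cdot\rangle}He^{i\langle k,\cdot\rangle}
\]
descends to $X$, with domain $W^{2,2}(X)$. The Bloch and Fermi varieties are
\[
 B=\{(k,\lambda)\in\cH\times\C:\lambda\in\spec H(k)\},\qquad
 F_\lambda=\{k\in\cH:(k,\lambda)\in B\};
\]
see \cite[Section 2.3]{KK}. For $\ell\in\Lambda$, the function $e_\ell=e^{i\langle\ell,\cdot\rangle}$ is defined on $X$, and $H(k+\ell)=e_\ell^{-1}H(k)e_\ell$. So $\Lambda$ acts on both varieties by translation in $k$. A variety is \emph{irreducible modulo periodicity} if this action is transitive on its irreducible components.

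For comparison, the same definitions for the Laplacian of the square torus give
\begin{equation}\label{eq:torus}
 F_0=\bigcup_{n\in\Z^2}\{k_1+n_1=i(k_2+n_2)\}\ \cup\
 \bigcup_{n\in\Z^2}\{k_1+n_1=-i(k_2+n_2)\},
\end{equation}
which has two orbits of components. When $g\ge2$ there is no explicitly solvable operator to start from.

For operators on $\R^d$, it is conjectured that the Bloch variety is irreducible modulo periodicity, and that so are the Fermi varieties outside a discrete set of energies \cite[Conjectures 5.17 and 5.35]{Ku16}. In \cite{Ku23} the first conjecture is extended to general periodic elliptic operators of second order. For $-\Delta+V$ it was proved by Kn\"orrer and Trubowitz \cite{KT} when $d=2$, and recently by Liu \cite{Liu26} for all $d$. Fermi varieties in dimensions two and three were studied in \cite{BKT,FKT,IKN,Kr}. In all of this work the period cell is a torus. Abelian covers of other closed manifolds are a standard setting for Floquet theory \cite{KK,KOS}, and for hyperbolic $X$ the real part of $B$ is the band structure of hyperbolic band theory \cite{MR}. We know of no irreducibility result in genus $g\ge2$, even for the hyperbolic Laplacian. We prove both conjectured properties in this setting, with no exceptional energy.

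\begin{theorem}\label{thm:main}
Let $g\ge2$, and let the metric, $A$ and $V$ be arbitrary as above. For every $\lambda\in\C$, the Fermi variety $F_\lambda$ is a nonempty hypersurface, irreducible modulo periodicity. The Bloch variety $B$ is irreducible modulo periodicity.
\end{theorem}

For real $V$ and $k$, let $\lambda_1(k)\le\lambda_2(k)\le\cdots$ be the eigenvalues of $H(k)$. The intervals $\lambda_j(\cH_\R)$ are the spectral bands of $H$. Kuchment and Vainberg \cite{KV} discovered that irreducibility of Fermi varieties is the key to excluding embedded eigenvalues. Here it yields an unconditional theorem of Rellich type.

\begin{theorem}\label{thm:rellich}
Let $V$ be real and let $\lambda$ be an interior point of a spectral band. If $u\in W^{2,2}(\wX)$ and $(H-\lambda)u$ has compact support, then $u$ has compact support. In particular, $\lambda$ is not an eigenvalue of $H+Q$ for any compactly supported $Q\in L^\infty(\wX)$.
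\end{theorem}

Generic simplicity of eigenvalues is usually obtained by varying the metric or the potential \cite{Uh}. The next result varies only finitely many parameters and applies to every operator, however symmetric.

\begin{corollary}\label{cor:simple}
Let $V$ be real. For almost every $k\in\cH_\R$, all eigenvalues of $H(k)$ are simple.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} fails in genus one, by \eqref{eq:torus}. It fails in dimension three: on the homology cover of a Heisenberg nilmanifold the Landau levels are flat bands (cf.\ \cite{KOS}). It also fails for smaller abelian covers. Indeed, let $X$ be a branched double cover of a torus, with a metric invariant under the covering involution and $A=V=0$, and restrict $k$ to forms pulled back from the torus. The resulting Bloch variety is the union of an even and an odd part, and only the even part contains $(0,0)$. We make no claim about variable metrics on $\R^d$.
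\end{remark}

On periodic graphs the varieties are algebraic, and irreducibility theorems can be found in \cite{FL,LS,Liu22}. Maximal abelian covers of graphs are studied in \cite{LMST}.

\subsection{Idea of the proof}
We adopt the strategy of Liu \cite{Liu26}. A projection theorem places every component over a ray of imaginary quasimomenta. Far out on the ray perturbation theory applies, and lattice translations together with holomorphic continuation bring all components to one sheet. His implementation uses Ueda's lemma and the explicit free spectrum. We have no free spectrum, and we work at fixed energy, so each step needs a different tool.

Write $k=a+b$, with $a$ of type $(0,1)$ and $b$ of type $(1,0)$. Modulo $\Lambda$, any quasimomentum has the form $a+b+\ell^{1,0}$ with $a,b$ bounded and $\ell\in\Lambda$. Up to lower order terms, the operator then becomes
\[
 e_\ell^{-1}(\partial+ib)\,e_\ell\,(\db+ia),
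\]
and the large parameter appears only in the oscillating factor $e_\ell$. The two first order factors have indices $g-1$ and $1-g$. Invertibility is therefore decided by a determinant of size $g-1$, which we compute by stationary phase in Section~\ref{sec:det}.

We send $\ell$ to infinity along a holomorphic form all of whose zeros have even order. A single term of the determinant then dominates, and
\[
 F_\lambda-\ell^{1,0}\ \longrightarrow\ \{a\in\Theta\}\cup\{\bar b\in\Theta\},
\]
where $\Theta$ is a theta divisor. This is the analogue of \eqref{eq:torus}. By convexity of the complement of an amoeba, every orbit of components survives in this limit (Theorem~\ref{thm:projection}). Lattice translations show that it fills one of the two divisors. Finally, at a crossing of the divisors the equation takes the form $\sigma\tau+\text{const}=0$, and a suitable choice of $\ell$ makes the constant positive. So the two divisors are limits of the same orbit.

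Several ingredients are borrowed. Large complex quasimomenta go back to Thomas \cite{Th}, and the factorization of the magnetic operator is used in \cite{BS}. Holomorphic phases with critical points were introduced into inverse problems by Bukhgeim \cite{Bu}, and on Riemann surfaces by Guillarmou and Tzou \cite{GT}. The picture of two sheets joined by handles comes from the theory of Fermi curves \cite{FKT,Kr}.

\section{Basics of analytic geometry and spectral theory}

\subsection{Analytic geometry}
A \emph{hypersurface} is a closed analytic set of pure codimension one. We use the following standard facts \cite{Ch,Ho}. The irreducible components of an analytic set form a locally finite family and are the closures of the connected components of its regular locus. The regular locus of an irreducible set stays connected when a proper analytic subset is removed. A hypersurface in $\C^N$ is the zero set of an entire function.

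Closed sets $Y_n\subset\C^N$ \emph{converge} to $Y_\infty$ if each point of $Y_\infty$ is a limit of points $y_n\in Y_n$, and each accumulation point of such a sequence lies in $Y_\infty$. Every sequence of closed sets has a convergent subsequence, possibly with empty limit.

\begin{lemma}\label{lem:dense}
Let hypersurfaces $Y_n\subset\C^N$ converge to $Y_\infty$, and let $\Sigma$ be analytic of codimension at least two. Then $Y_\infty\setminus\Sigma$ is dense in $Y_\infty$.
\end{lemma}
\begin{proof}
Suppose that $Y_\infty\subset\Sigma$ near a point $y\in Y_\infty$. Choose a complex $2$-plane through $y$ that meets $\Sigma$ in an isolated point there. A small ball in this plane, centered at $y$, has boundary disjoint from $Y_\infty$. Translate the ball so that its center is $y_n\in Y_n$, where $y_n\to y$. For large $n$, a defining function of $Y_n$ vanishes at the center and nowhere on the boundary. In two variables this contradicts Hartogs' theorem.
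\end{proof}

The next lemma is the familiar convexity property of amoebas \cite[Chapter 6]{GKZ}.

\begin{lemma}\label{lem:convex}
If $Y\subset\cH$ is a $\Lambda$-invariant hypersurface, then $\Ima Y\subset\cH_\R$ is closed, and each connected component of its complement is convex.
\end{lemma}
\begin{proof}
Closedness follows from compactness of $\cH_\R/\Lambda$. Let $Y=\{f=0\}$ with $f$ entire, and let $\Omega$ be a component of the complement. By Bochner's tube theorem \cite[Theorem 2.5.10]{Ho}, $1/f$ extends holomorphically from $\cH_\R+i\Omega$ to its convex hull. So the convex hull of $\Omega$ misses $\Ima Y$, and equals $\Omega$.
\end{proof}

\subsection{Spectral theory}
The operators $H(k)-\lambda:W^{2,2}(X)\to L^2(X)$ form a holomorphic Fredholm family of index zero. Locally in $(k,\lambda)$, their kernels are therefore isomorphic to the kernels of a holomorphic square matrix, and the inverse is meromorphic unless it exists nowhere \cite{Ku93}. In particular, $B$ and $F_\lambda$ are locally zero sets of single holomorphic functions.

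The exact part of $A$ can be removed by a gauge transformation, and the harmonic part only translates $k$ by a real vector. By the Hodge decomposition we may thus assume $A=*dh$ with $h$ smooth and real. Then $iA=\partial h-\db h$, for the complex structure defined by the metric.

For $a\in\cH^{0,1}$ and $b\in\cH^{1,0}$, put $\db_a=\db+ia\wedge{}$ and $\partial_b=\partial+ib\wedge{}$. The two parts of $d+iA+i(a+b)$ are $e^{-h}\partial_be^h$ and $e^h\db_ae^{-h}$, and
\[
 \bigl(H(a+b)u\bigr)\vol=-2i\,e^{-h}\partial_b\bigl(e^{2h}\db_a(e^{-h}u)\bigr)+u\,(V\vol-dA).
\]
For $\ell\in\Lambda$ we have $\partial_{b+\ell^{1,0}}=e_\ell^{-1}\partial_be_\ell$. Set
\[
 E=E_\ell=e^{2h}e_\ell,\qquad W=\frac1{2i}\bigl((V-\lambda)\vol-dA\bigr).
\]
With $u=e^hv$ and $f_0=\frac i2e^{-h}f\vol$, the equation $(H(a+b+\ell^{1,0})-\lambda)u=f$ becomes
\begin{equation}\label{eq:factor}
 \partial_b(E\,\db_av)=E\,(vW+f_0).
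\end{equation}

\subsection{Cauchy--Riemann operators}
Let $L_a$ be the trivial smooth line bundle with holomorphic structure $\db_a$. The map $a\mapsto L_a$ identifies $\cH^{0,1}/\Lambda^{0,1}$ with $\operatorname{Pic}^0(X)$, where $\Lambda^{0,1}=\{\ell^{0,1}:\ell\in\Lambda\}$. Put
\[
 N_a=\{\xi\in\Omega^{1,0}:\db_{-a}\xi=0\}=H^0(K_X\otimes L_a^{-1}),\qquad
 N_b'=\{\eta\in\Omega^{0,1}:\partial_b\eta=0\}=\overline{N_{\bar b}}.
\]
The range of $\db_a$ on functions consists of the forms $\psi$ with $\int\xi\wedge\psi=0$ for all $\xi\in N_a$. If $a\notin\Lambda^{0,1}$, then $\db_a$ is injective on functions, and $\dim N_a=g-1$ by Riemann--Roch. We work on the set
\[
 \cR=\{a+b:\ a\notin\Lambda^{0,1},\ \bar b\notin\Lambda^{0,1}\}\subset\cH,
\]
whose complement is analytic of codimension $g\ge2$.

Fix $a_0\notin\Lambda^{0,1}$, and smooth forms $\psi_1,\dots,\psi_{g-1}$ spanning a complement to the range of $\db_{a_0}$. For $a$ near $a_0$ and $q\in\{4/3,2\}$, the map $(v,c)\mapsto\db_av+\sum c_j\psi_j$ is an isomorphism $W^{1,q}\oplus\C^{g-1}\to L^q$. Its inverse has the form
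\[
 \psi\longmapsto\Bigl(G_a\psi,\ \bigl(\textstyle\int\xi^j(a)\wedge\psi\bigr)_j\Bigr).
\]
Here $G_a$ is a left inverse of $\db_a$, and $\xi^1(a),\dots,\xi^{g-1}(a)$ is a basis of $N_a$. Both are holomorphic in $a$. By Sobolev embedding, $G_a$ is bounded from $L^{4/3}$ to $L^2$ and compact on $L^2$.

Apply the same construction near $\bar b_0\notin\Lambda^{0,1}$ and conjugate. We obtain a basis $\eta^j(b)=\overline{\xi^j(\bar b)}$ of $N_b'$ and a left inverse $\psi\mapsto\overline{G_{\bar b}\bar\psi}$ of $\partial_{-b}$, both holomorphic in $b$. Define $G_b'$ on $2$-forms $\phi$ by
\begin{equation}\label{eq:transpose}
 \int\psi\wedge G_b'\phi=-\int\overline{G_{\bar b}\bar\psi}\;\phi
 \qquad\text{for all }\psi\in\Omega^{1,0}.
\end{equation}
Then $G_b'$ is compact on $L^2$, and integration by parts gives $\partial_bG_b'\phi=\phi$.

A \emph{chart} is a product of small balls around $a_0$ and $b_0$, near whose closure these objects are defined. If $b_0=\bar a_0$, we make the same choices on both sides. We write $\|\xi\|$ and $\|\eta\|$ for $L^2$ norms. By ellipticity they control all derivatives of $\xi\in N_a$ and $\eta\in N_b'$, uniformly on a chart.

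\section{The determinant at infinity}\label{sec:det}

Fix a holomorphic $1$-form $\omega\ne0$, and let $\Pi=\{2\Rea(\zeta\omega):\zeta\in\C\}\subset\cH_\R$. A sequence of lattice vectors $\ell\in\Lambda$, whose index we suppress, is \emph{admissible} if
\[
 \ell=2\Rea(\zeta\omega)+r,\qquad s:=|\zeta|\to\infty,\qquad r\text{ bounded}.
\]
It is \emph{tuned} if moreover $\zeta=s$, $r\to0$, and $e_\ell(p)\to1$ at every zero $p$ of $\omega$. Tuned sequences exist. Indeed, fix a path from $x_0$ to each zero. The one-parameter subgroup
\[
 s\longmapsto\Bigl(2s\Rea\omega,\ \bigl(2s\Rea\textstyle\int_{x_0}^p\omega\bigr)_p\Bigr)
\]
of the compact torus $\cH_\R/\Lambda\times\prod_p\R/2\pi\Z$ returns arbitrarily close to $0$ at arbitrarily large times.

In this section all limits are taken along an admissible sequence. All estimates are uniform for $a+b$ in a chart and $\lambda$ in a bounded disk $\DD$.

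At a zero $p$ of order $m_p$, choose a coordinate $z$ with $\omega=d(z^{m_p+1})$. Put
\[
 I=\{(p,j):0\le j<m_p\},\qquad \alpha_{p,j}=\frac{j+1}{m_p+1},\qquad
 \rho_p=s^{-1/(m_p+1)},\qquad \rho=\max_p\rho_p.
\]
The set $I$ has $2g-2$ elements. Near $p$, forms $\xi\in N_a$ and $\eta\in N_b'$ have expansions
\begin{equation}\label{eq:jets}
 \xi=e^{i\int_pa}\sum_{j\ge0}\xi_{p,j}z^j\,dz,\qquad
 \eta=e^{-i\int_pb}\sum_{j\ge0}\eta_{p,j}\bar z^j\,d\bar z.
\end{equation}
If $\xi_t=0$ for all $t\in I$, then $\xi/\omega$ is a holomorphic section of $L_a^{-1}$, so $\xi=0$. Hence
\[
 |\xi|_s=\Bigl(\sum_{t\in I}s^{-2\alpha_t}|\xi_t|^2\Bigr)^{1/2}
\]
is a norm on $N_a$. We define $|\eta|_s$ in the same way. Since $s^{-\alpha_t}\ge s^{-1}\rho^{-1}$ for all $t\in I$,
\begin{equation}\label{eq:norms}
 s^{-1}\|\xi\|\le C\rho|\xi|_s,\qquad s^{-1}\|\eta\|\le C\rho|\eta|_s.
\end{equation}
For $t=(p,j)\in I$, set
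\[
 \gamma_t=\frac{\pi e^{-2h(p)}}{m_p+1}\,\frac{\Gamma(\alpha_t)}{\Gamma(1-\alpha_t)}>0,
 \qquad c_t=\gamma_t\,e_\ell(p)^{-1}.
\]

\begin{lemma}\label{lem:osc}
Uniformly for $\xi\in N_a$ and $\eta\in N_b'$,
\begin{align}
 \frac i2\int E^{-1}\xi\wedge\eta&=\sum_{t\in I}c_ts^{-2\alpha_t}\xi_t\eta_t+o(1)|\xi|_s|\eta|_s,\label{eq:main-term}\\
 \|G_a(E^{-1}\eta)\|_2&=o(1)|\eta|_s.\label{eq:small}
\end{align}
Moreover, $\|G_aE^{-1}G_b'\|_{L^2\to L^2}\to0$.
\end{lemma}
\begin{proof}
Use fixed radial cutoffs $\chi$ at the zeros of $\omega$. Away from the zeros, two integrations by parts bound the contribution to \eqref{eq:main-term} by $Cs^{-2}\|\xi\|\|\eta\|$. This is negligible by \eqref{eq:norms}. Near a zero $p$ of order $m$, the contribution is
\[
 e_\ell(p)^{-1}e^{-2h(p)}\int e^{-2i\Rea(\zeta z^{m+1})}\chi\,\Psi\,
 \Bigl(\sum_j\xi_{p,j}z^j\Bigr)\Bigl(\sum_l\eta_{p,l}\bar z^l\Bigr)\,d^2z.
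\]
The function $\Psi=\exp\bigl(2h(p)-2h+i\int_p(a-b-r)\bigr)$ has bounded derivatives, and $\Psi(0)=1$.

If a smooth compactly supported $\phi$ vanishes to order $n$ at $0$, then
\begin{equation}\label{eq:dyadic}
 \Bigl|\int e^{-2i\Rea(\zeta z^{m+1})}\phi\,d^2z\Bigr|\le C\rho_p^{n+2},
\end{equation}
with $C$ controlled by finitely many derivatives of $\phi$. To see this, use a dyadic partition of unity. The part $|z|\lesssim\rho_p$ is estimated directly. On $|z|\sim2^\nu\rho_p$, rescaling and integration by parts give $C_N(2^\nu\rho_p)^{n+2}2^{-\nu N}$ for every $N$.

By \eqref{eq:dyadic} and $\rho_p^{m+1}=s^{-1}$, discarding the tails $j\ge m$ and $l\ge m$ costs at most
\[
 C\bigl(s^{-1}\|\xi\|\,|\eta|_s+s^{-1}|\xi|_s\|\eta\|+s^{-2}\|\xi\|\|\eta\|\bigr)\le C\rho|\xi|_s|\eta|_s.
\]
Replacing $\Psi$ by $1$ in the remaining terms costs at most $C\rho_p|\xi|_s|\eta|_s$. The rotation $z\mapsto e^{2\pi i/(m+1)}z$ now shows that the terms with $j\ne l$ vanish. For $j=l$, substitute $w=z^{m+1}$ and write $\alpha=\alpha_{p,j}\in(0,1)$. The Fourier transform of $|w|^{2\alpha-2}$ gives
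\[
 \frac1{m+1}\int e^{-2i\Rea(\zeta w)}\chi\,|w|^{2\alpha-2}\,d^2w
 =\frac\pi{m+1}\frac{\Gamma(\alpha)}{\Gamma(1-\alpha)}\,s^{-2\alpha}+O(s^{-2}).
\]
This proves \eqref{eq:main-term}.

For \eqref{eq:small}, let $\chi_s$ be a cutoff equal to $1$ on the disks $|z|\le\rho_p$, supported in the disks $|z|\le2\rho_p$, with gradient $O(\rho_p^{-1})$ there. Put
\[
 w=\frac i{\bar\zeta}\,E^{-1}(1-\chi_s)\frac\eta{\bar\omega},\qquad R=E^{-1}\eta-\db_aw.
\]
Since $\db E^{-1}=-(i\bar\zeta\bar\omega+ir^{0,1}+2\db h)E^{-1}$, we have
\[
 ER=\chi_s\eta-\frac i{\bar\zeta}\bigl(\db_a-ir^{0,1}-2\db h\bigr)\Bigl((1-\chi_s)\frac\eta{\bar\omega}\Bigr).
\]
For $j<m_p$ and $|z|\ge\rho_p$, we have $s^{-1}|\eta_{p,j}||z|^{j-m_p}\le|\eta|_s\,\rho_p/|z|$. For $|z|\le2\rho_p$, we have $|\eta(z)|\le C|\eta|_s/\rho_p$. Together with \eqref{eq:jets} and \eqref{eq:norms}, these bounds give
\[
 |w|\le C|\eta|_s\sum_p\frac{\rho_p}{\rho_p+d_p},\qquad
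 |R|\le C|\eta|_s\sum_p\frac{\rho_p}{(\rho_p+d_p)^2},
\]
where $d_p$ is the distance to $p$. So $\|w\|_2+\|R\|_{4/3}\le C\rho^{1/2}|\eta|_s$. Since $G_a(E^{-1}\eta)=w+G_aR$, we obtain \eqref{eq:small}.

Finally, $E^{-1}$ is bounded and, by nonstationary phase, tends to zero against test functions supported away from the zeros of $\omega$. So multiplication by $E^{-1}$ tends to $0$ in the weak operator topology. The operators $G_a$ and $G_b'$ are compact and range over norm-compact sets. This proves the last assertion.
\end{proof}

From now on $T$ ranges over the subsets of $I$ with $g-1$ elements. Fix an ordering of $I$, and put
\[
 \alpha_T=\sum_{t\in T}\alpha_t,\qquad \gamma_T=\prod_{t\in T}\gamma_t,\qquad c_T=\prod_{t\in T}c_t,
\]
\[
 \theta_T(a)=\det\bigl(\xi^j(a)_t\bigr)_{t\in T,\,j},\qquad
 \theta_T^*(b)=\det\bigl(\eta^j(b)_t\bigr)_{t\in T,\,j}=\overline{\theta_T(\bar b)}.
\]
These minors are holomorphic. Since $\xi\mapsto(\xi_t)_{t\in I}$ is injective, the $\theta_T$ have no common zero.

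\begin{proposition}\label{prop:det}
Fix a chart and a disk $\DD$. For large $s$ there is a holomorphic function $D_\ell(a,b,\lambda)$ on their product with the following properties, where $k=a+b+\ell^{1,0}$.
\begin{enumerate}
\item $(k,\lambda)\in B$ if and only if $D_\ell=0$. At a zero where $dD_\ell\ne0$, the kernel of $H(k)-\lambda$ is one-dimensional.
\item If $D_\ell\ne0$, then $\|(H(k)-\lambda)^{-1}\|_{L^2\to L^2}\le C(1+|D_\ell|^{-1})$.
\item We have
\begin{equation}\label{eq:expansion}
 D_\ell=\sum_Tc_Ts^{-2\alpha_T}\theta_T(a)\theta_T^*(b)
 +o(1)\max_T\bigl|s^{-\alpha_T}\theta_T(a)\bigr|\,\max_T\bigl|s^{-\alpha_T}\theta_T^*(b)\bigr|.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Put $J\phi=E^{-1}G_b'(E\phi)$ and $\mathcal Kv=G_aJ(vW)$. By Lemma~\ref{lem:osc}, $\|\mathcal K\|\le1/2$ on $L^2$ for large $s$. Equation \eqref{eq:factor} holds if and only if, for some $\eta\in N_b'$,
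\[
 \db_av=J(vW+f_0)+E^{-1}\eta.
\]
The form $\eta$ is determined by $v$ and $f_0$. This equation is in turn equivalent to the two conditions
\begin{gather}
 v=(1-\mathcal K)^{-1}G_a(Jf_0+E^{-1}\eta),\label{eq:v}\\
 \int\xi\wedge\bigl(J(vW+f_0)+E^{-1}\eta\bigr)=0\qquad(\xi\in N_a).\label{eq:solv}
\end{gather}
Define a bilinear form on $N_a\times N_b'$ by
\[
 M(\xi,\eta)=\frac i2\int E^{-1}\xi\wedge\eta
 +\frac i2\int\xi\wedge J\bigl(W(1-\mathcal K)^{-1}G_a(E^{-1}\eta)\bigr),
\]
and let $D_\ell=\det M(\xi^i(a),\eta^j(b))$. For $f_0=0$, substituting \eqref{eq:v} in \eqref{eq:solv} identifies the kernel of $H(k)-\lambda$ with the right kernel of $M$. The differential of the determinant vanishes at matrices of corank at least two, so (1) follows. For general $f_0$, the same substitution gives a linear system for $\eta$ with bounded matrix $M$ and right side $O(\|f\|_2)$. Cramer's rule and \eqref{eq:v} give (2).

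By \eqref{eq:transpose}, the second term of $M$ is at most
\[
 C\,\|G_{\bar b}(E_{-\ell}^{-1}\bar\xi)\|_2\,\|G_a(E_\ell^{-1}\eta)\|_2.
\]
Here $\bar\xi\in N'_{\bar a}$, and the sequence $-\ell$ is admissible. So \eqref{eq:small} applies to both factors, and the product is $o(1)|\xi|_s|\eta|_s$. Thus $M$ has the expansion \eqref{eq:main-term}.

Let $P=(s^{-\alpha_t}\xi^j(a)_t)$ and $P'=(s^{-\alpha_t}\eta^j(b)_t)$. These are injective $(2g-2)\times(g-1)$ matrices. View the error in \eqref{eq:main-term} as a bilinear form on their ranges, and extend it by zero on the orthogonal complements. The matrix of $M$ then equals
\[
 P^{\mathsf t}\bigl(\operatorname{diag}(c_t)+\mathcal E\bigr)P',\qquad\|\mathcal E\|\to0.
\]
Each minor of the middle factor differs by $o(1)$ from the corresponding minor of $\operatorname{diag}(c_t)$. The Cauchy--Binet formula gives \eqref{eq:expansion}.
\end{proof}

\section{Projection of irreducible components}\label{sec:projection}

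In this section we show that every orbit of components of $F_\lambda$ reaches the region described by Proposition~\ref{prop:det}.

\subsection{The limiting divisor}
The surface $X$ has an odd theta characteristic \cite{Mu}, and such a square root of $K_X$ has a nonzero holomorphic section. Let $\omega$ be the square of this section. We keep this $\omega$ in Sections~\ref{sec:projection} and~\ref{sec:proof}. All $m_p$ are even. Put
\[
 S=\{(p,j):0\le j<m_p/2\}.
\]
This set has $g-1$ elements, and we identify it with the divisor $\sum_p(m_p/2)p$. We have $\alpha_t<1/2$ on $S$ and $\alpha_t>1/2$ on $I\setminus S$. Hence $\alpha_S<\alpha_T$ for all $T\ne S$. By \eqref{eq:expansion}, along every admissible sequence,
\begin{equation}\label{eq:limit}
 c_S^{-1}s^{2\alpha_S}D_\ell(a,b,\lambda)\longrightarrow\theta_S(a)\theta_S^*(b).
\end{equation}

Let
\[
 \Theta=\{a\in\cH^{0,1}:H^0(K_X\otimes L_a^{-1}(-S))\ne0\}.
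\]
This is the preimage of the theta divisor $W_{g-1}\subset\operatorname{Pic}^{g-1}(X)$, and it contains $\Lambda^{0,1}$. For $a\notin\Lambda^{0,1}$, the function $\theta_S$ is the determinant of the evaluation map from $H^0(K_X\otimes L_a^{-1})$ to the sections over $S$. The kernel and cokernel of this map are the two cohomology groups of $K_X\otimes L_a^{-1}(-S)$. So $\theta_S$ is the standard determinantal equation of $W_{g-1}$. It is classical that $W_{g-1}$ is irreducible and that this equation is reduced \cite[Chapters IV and VI]{ACGH}. Consequently $d\theta_S\ne0$ at the regular points of $\Theta$ outside $\Lambda^{0,1}$, and $\Lambda^{0,1}$ permutes the irreducible components of $\Theta$ transitively.

Define
\[
 \cD_1=\{a+b:a\in\Theta\},\qquad \cD_2=\{a+b:\bar b\in\Theta\},\qquad \cD=\cD_1\cup\cD_2.
\]
Each $\cD_i$ is a single $\Lambda$-orbit of irreducible hypersurfaces, and $\cH\setminus\cD\subset\cR$. Let $\cD^\circ$ be the set of regular points of $\cD$ that lie in $\cR$. Then $\cD\setminus\cD^\circ$ is analytic of codimension at least two in $\cH$.

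\begin{lemma}\label{lem:local}
Fix an admissible sequence and a disk $\DD$.
\begin{enumerate}
\item If $\mathcal C\subset\cH\setminus\cD$ is compact, then $B$ misses $(\mathcal C+\ell^{1,0})\times\DD$ for large $s$.
\item Every point of $\cD^\circ$ has a neighborhood $U$ with the following properties for large $s$. The set $B\cap((U+\ell^{1,0})\times\DD)$ is a connected complex manifold, on which $\dim\ker(H(k)-\lambda)=1$. For each $\lambda\in\DD$, the set $(F_\lambda-\ell^{1,0})\cap U$ is a nonempty connected smooth hypersurface, and it converges to $\cD\cap U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{eq:limit}. For (2), choose coordinates $(t,t')$ with $t=\theta_S\theta_S^*$, and let $U$ be a small polydisk. By \eqref{eq:limit} and Rouch\'e's theorem, $D_\ell$ has exactly one zero in $t$ for each $(t',\lambda)$, and this zero is simple. The zero set is thus a holomorphic graph $t=\phi_\ell(t',\lambda)$, with $\phi_\ell\to0$ uniformly. Now apply Proposition~\ref{prop:det}(1).
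\end{proof}

In particular, $F_\lambda$ is neither empty nor equal to $\cH$. So $F_\lambda$ and $B$ are hypersurfaces.

\subsection{Limits of components}
Fix $\lambda$, and let $Y$ be a nonempty $\Lambda$-invariant union of irreducible components of $F_\lambda$.

\begin{lemma}\label{lem:four}
If $Y-\ell^{1,0}$ converges to $Y_\infty$ along an admissible sequence, then $Y_\infty$ is one of the sets $\varnothing$, $\cD_1$, $\cD_2$, $\cD$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:local}(1), $Y_\infty\subset\cD$. Let $U$ be as in Lemma~\ref{lem:local}(2), around a point of $Y_\infty\cap\cD^\circ$. For large $s$, the set $Y-\ell^{1,0}$ meets the connected smooth hypersurface $(F_\lambda-\ell^{1,0})\cap U$, and therefore contains it. Hence $Y_\infty\cap\cD^\circ$ is open and closed in $\cD^\circ$. By Lemma~\ref{lem:dense}, it is dense in $Y_\infty$. So $Y_\infty$ is a union of irreducible components of $\cD$. It is also $\Lambda$-invariant, which leaves the four stated possibilities.
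\end{proof}

\begin{theorem}\label{thm:projection}
The limit in Lemma~\ref{lem:four} is never empty.
\end{theorem}
\begin{proof}
Put $\delta(y)=\dist(y,\Ima Y)$ for $y\in\cH_\R$. We have $\Ima\ell^{1,0}=\frac12*\ell$, and $*$ preserves the real plane $\Pi$. So $\Ima\ell^{1,0}$ stays at bounded distance from $\Pi$ along any admissible sequence. Conversely, any sequence tending to infinity in $\Pi$ stays at bounded distance from $\Ima\ell^{1,0}$ for some admissible sequence. If $\delta(\Ima\ell^{1,0})$ is bounded, then by $\Lambda$-invariance all the sets $Y-\ell^{1,0}$ meet a fixed bounded set, and their limits are nonempty. It therefore suffices to show that $\delta$ is bounded on $\Pi$.

We first claim that
\begin{equation}\label{eq:dichotomy}
 y_n\in\Pi,\quad |y_n|\to\infty,\quad\sup_n\delta(y_n)<\infty
 \qquad\Longrightarrow\qquad\liminf_n\delta(y_n)=0.
\end{equation}
Choose an admissible sequence with $y_n-\Ima\ell_n^{1,0}$ bounded. After passing to a subsequence, this difference tends to some $y_\infty$, and $Y-\ell_n^{1,0}$ tends to a nonempty set. By Lemma~\ref{lem:four}, that set contains $\cD_1$ or $\cD_2$. Both $a\mapsto\Ima a$ and $b\mapsto\Ima b$ map onto $\cH_\R$, so each $\cD_i$ has a point with imaginary part $y_\infty$. This proves \eqref{eq:dichotomy}.

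By \eqref{eq:dichotomy}, there is $R$ such that $\delta\ne1$ on $\Pi_R=\{y\in\Pi:|y|>R\}$. Since $\Pi_R$ is connected, either $\delta<1$ on $\Pi_R$ or $\delta>1$ on $\Pi_R$. In the first case we are done. In the second, $\Pi_R$ lies in one component $\Omega$ of $\cH_\R\setminus\Ima Y$. By Lemma~\ref{lem:convex}, $\Omega$ is convex and open. Hence it contains $\Pi$ and is invariant under translation by $\Pi$. On $\Omega$ we have $\delta=\dist(\cdot,\partial\Omega)$, so $\delta$ is a positive constant on $\Pi$. This contradicts \eqref{eq:dichotomy}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The results so far show that $F_\lambda$ has at most two orbits of components. The next lemma describes the crossing of $\cD_1$ and $\cD_2$.

Choose a regular point $a_0\in\Theta\setminus\Lambda^{0,1}$; such points exist because $g\ge2$. Take a chart at $a_0+\bar a_0$, and a holomorphic disk $a(\sigma)$ with $a(0)=a_0$ and $\theta_S(a(\sigma))=\sigma$. Put $b(\tau)=\overline{a(\bar\tau)}$, so that $\theta_S^*(b(\tau))=\tau$. For fixed $\lambda$, the function
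\[
 \Delta_\ell(\sigma,\tau)=D_\ell(a(\sigma),b(\tau),\lambda)
\]
is holomorphic near a fixed closed bidisk $|\sigma|,|\tau|\le r_0$. Let
\[
 \alpha_*=\min\{\alpha_T:\theta_T(a_0)\ne0\}>\alpha_S,\qquad
 \gamma_*=\sum_{\alpha_T=\alpha_*}\gamma_T|\theta_T(a_0)|^2>0,\qquad
 \varepsilon=s^{\alpha_S-\alpha_*}.
\]

\begin{lemma}\label{lem:handle}
Along a tuned sequence, locally uniformly on $\C^2$,
\[
 s^{2\alpha_*}\Delta_\ell(\varepsilon\sigma,\varepsilon\tau)\longrightarrow\gamma_S\,\sigma\tau+\gamma_*.
\]
\end{lemma}
\begin{proof}
Consider $s^{\alpha_*-\alpha_T}\theta_T(a(\varepsilon\sigma))$. For $T=S$ it equals $\sigma$. If $\alpha_S<\alpha_T<\alpha_*$, then $\theta_T(a_0)=0$, so it is $O(s^{\alpha_S-\alpha_T})$ and tends to $0$. If $\alpha_T=\alpha_*$, it tends to $\theta_T(a_0)$. If $\alpha_T>\alpha_*$, it tends to $0$. The same holds for $\theta_T^*(b(\varepsilon\tau))$, with limits $\tau$, $0$, $\overline{\theta_T(a_0)}$ and $0$. Since the sequence is tuned, $c_T\to\gamma_T$. Substitution in \eqref{eq:expansion} completes the proof.
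\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
We begin with $F_\lambda$. Let $Y$ be the union of one orbit of components, and let $Y'$ be the union of all remaining components. Suppose that $Y'\ne\varnothing$. Take a tuned sequence along which both $Y-\ell^{1,0}$ and $Y'-\ell^{1,0}$ converge. By Theorem~\ref{thm:projection}, each limit contains $\cD_1$ or $\cD_2$. They cannot contain the same $\cD_i$, for then $Y$ and $Y'$ would share a smooth piece given by Lemma~\ref{lem:local}(2), and hence a component. After exchanging the names if necessary,
\[
 Y-\ell^{1,0}\longrightarrow\cD_1,\qquad Y'-\ell^{1,0}\longrightarrow\cD_2.
\]

Let $Z$ and $Z'$ be the preimages of $Y-\ell^{1,0}$ and $Y'-\ell^{1,0}$ in the open bidisk under the map $(\sigma,\tau)\mapsto a(\sigma)+b(\tau)$. Their union is the zero set of $\Delta_\ell$, and each is empty or of pure dimension one. On $Z$ we have $|\sigma|=o(1)$ uniformly. So $Z$, if nonempty, is a finite branched cover of the disk $|\tau|<r_0$. By \eqref{eq:limit}, $\Delta_\ell(\cdot,\tau)$ has only one zero when $r_0/2<|\tau|<r_0$. The cover therefore has one sheet: $Z$ is a holomorphic graph $\sigma=\phi_\ell(\tau)$, with $\phi_\ell\to0$ uniformly. In the same way, $Z'$ is empty or a graph $\tau=\psi_\ell(\sigma)$ with $\psi_\ell\to0$. By Cauchy's estimate, $\phi_\ell'$ and $\psi_\ell'$ tend to $0$ uniformly near the origin.

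Choose $(\sigma_0,\tau_0)$ on the hyperbola $\gamma_S\sigma\tau+\gamma_*=0$. By Lemma~\ref{lem:handle} and Hurwitz's theorem, $\Delta_\ell$ has zeros $(\varepsilon\sigma_\ell,\varepsilon\tau_\ell)$ with $(\sigma_\ell,\tau_\ell)\to(\sigma_0,\tau_0)$. Along a subsequence they all lie on the same graph, say on $Z$. Then $\varepsilon^{-1}\phi_\ell(\varepsilon\tau)\to\sigma_0$ for every $\tau\in\C$. Lemma~\ref{lem:handle} now gives
\[
 \gamma_S\sigma_0\tau+\gamma_*=0\qquad\text{for all }\tau\in\C,
\]
which is false at $\tau=0$. Thus $Y'=\varnothing$, and $F_\lambda$ is irreducible modulo periodicity.

Now let $\mathcal Y_1$ and $\mathcal Y_2$ each be the union of an orbit of components of $B$. Choose $\mu_i\in\C$ such that the fiber $\{k:(k,\mu_i)\in\mathcal Y_i\}$ is nonempty. This fiber is the zero set of an entire function, is $\Lambda$-invariant, and lies in $F_{\mu_i}$. By the first part, it equals $F_{\mu_i}$. Apply Lemma~\ref{lem:local}(2) with a disk containing $\mu_1$ and $\mu_2$. It gives a connected open subset of the regular locus of $B$ that meets both $\mathcal Y_1$ and $\mathcal Y_2$. Hence they share a component, and $\mathcal Y_1=\mathcal Y_2$.
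\end{proof}

\section{Proofs of Theorem~\ref{thm:rellich} and Corollary~\ref{cor:simple}}

The first step of the next proof is the division argument of \cite{KV}. The second uses Proposition~\ref{prop:det} in place of a unique continuation theorem at infinity.

\begin{proof}[\bf Proof of Theorem~\ref{thm:rellich}]
Put $f=(H-\lambda)u$. The Gelfand transform and its inverse are
\begin{equation}\label{eq:gelfand}
 \widehat u(k,x)=\sum_{n\in H_1(X,\Z)}e^{-i\langle k,nx\rangle}u(nx),\qquad
 u(x)=\int_{\cH_\R/\Lambda}e^{i\langle k,x\rangle}\widehat u(k,x)\,dk,
\end{equation}
where $dk$ has total mass one. The function $\widehat u$ is locally square integrable on $\cH_\R$, with values in $L^2(X)$. Since $f$ has compact support, $\widehat f$ is entire and $\|\widehat f(k)\|\le Ce^{C|\Ima k|}$. The function
\[
 \Phi(k)=(H(k)-\lambda)^{-1}\widehat f(k)
\]
is meromorphic, with poles in $F_\lambda$. It satisfies $\Phi(k+\ell)=e_\ell^{-1}\Phi(k)$, and it equals $\widehat u$ almost everywhere on $\cH_\R$.

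\emph{Step 1: $\Phi$ is entire.} Some band function takes values on both sides of $\lambda$. So the real analytic set $F_\lambda\cap\cH_\R$ disconnects $\cH_\R$, and contains a real analytic manifold $N$ of dimension $2g-1$. Since $N$ is totally real, no open piece of it lies in a complex analytic set of dimension $2g-2$ or less. In particular, $N$ contains a regular point of $F_\lambda$.

Near this point write $\Phi=\varphi/t^m$, where $t$ is a reduced equation of $F_\lambda$, $\varphi$ is holomorphic, and $m\ge0$ is minimal. If $m\ge1$, then $\varphi$ is nonzero at some point of $N$. Near that point $\|\Phi(k)\|\ge c/\dist(k,N)$ for real $k$, contradicting square integrability. Hence $m=0$. The polar set of $\Phi$ is a $\Lambda$-invariant union of components of $F_\lambda$, and we have shown that it omits one. By Theorem~\ref{thm:main} it is empty.

\emph{Step 2: growth of $\Phi$.} Let $\omega$ now be a holomorphic form with simple zeros, and take a tuned sequence. Then $\alpha_T=(g-1)/2$ for all $T$, and \eqref{eq:expansion} gives
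\[
 s^{g-1}D_\ell\longrightarrow\mathcal G(a,b)=\sum_T\gamma_T\theta_T(a)\theta_T^*(b).
\]
A change of bases multiplies $\mathcal G$ by a nonvanishing function. So $\{\mathcal G=0\}$ is a well defined analytic subset of $\cR$. Its complement $\mathcal O\subset\cR$ is nonempty, because $\mathcal G(a,\bar a)>0$. By Proposition~\ref{prop:det}(2), for large $s$,
\begin{equation}\label{eq:growth}
 \|\Phi(\kappa+\ell^{1,0})\|\le e^{Cs},
\end{equation}
uniformly for $\kappa$ in any compact subset of $\mathcal O$.

Let $\kappa_0\in\cH$ be arbitrary, and take a complex line through $\kappa_0$ and a point of $\mathcal O$. The line meets $\cH\setminus\cR$ in a discrete set, whose complement in the line is connected. So it meets $\cH\setminus\mathcal O$ in a countable set, and some circle on it centered at $\kappa_0$ lies in $\mathcal O$. Small translates of this circle stay in a compact subset of $\mathcal O$. By Step 1 and the maximum principle, \eqref{eq:growth} holds near $\kappa_0$. Hence it holds on every compact subset of $\cH$.

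\emph{Step 3: support of $u$.} The function $e^{i\langle k,x\rangle}\Phi(k,x)$ is entire and $\Lambda$-periodic in $k$. We may therefore shift the contour in \eqref{eq:gelfand} by $\ell^{1,0}$. Since $\Ima\ell^{1,0}=s\Ima\omega+o(1)$, estimate \eqref{eq:growth} shows, as $s\to\infty$, that $u=0$ on the set $\{x:\langle\Ima\omega,x\rangle>C\}$.

The canonical system has no base points, so by Bertini's theorem there is a basis $\omega_1,\dots,\omega_g$ of holomorphic forms with simple zeros. Apply the above to $\pm\omega_j$ and $\pm i\omega_j$. The map $x\mapsto(\langle\omega_j,x\rangle)_j$ from $\wX$ to $\C^g$ is proper, and we have shown that it is bounded on the support of $u$. So the support is compact.

Finally, if $(H+Q)u=\lambda u$, then $(H-\lambda)u=-Qu$ has compact support, and hence so does $u$. Since $\wX$ is connected and noncompact, unique continuation \cite{Ar} gives $u=0$.
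\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:simple}]
The set $B_2=\{(k,\lambda):\dim\ker(H(k)-\lambda)\ge2\}$ is locally defined by the vanishing of minors of a holomorphic matrix. It is thus an analytic, $\Lambda$-invariant subset of $B$. By Lemma~\ref{lem:local}(2), $B_2\ne B$. By Theorem~\ref{thm:main}, it contains no component of $B$, so $\dim B_2\le2g-1$. Its projection to $\cH$ is then a countable union of locally closed complex submanifolds of positive codimension. Each of these meets $\cH_\R$ in a null set. For real $k$ outside their union, the self-adjoint operator $H(k)$ has only simple eigenvalues.
\end{proof}

\end{document}
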